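\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[centering,textwidth=6.5in,textheight=9in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Hyperbolicity and ergodicity for symmetric lemon billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
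Let $\cQ(b)$ be the intersection of two unit disks whose centers are at distance $b\in(0,2)$. We prove that the billiard on $\cQ(b)$ is ergodic if and only if $b=1$, that is, when each arc passes through the center of the other. For this table the billiard map has nonzero Lyapunov exponents almost everywhere and is Bernoulli, although its correlations need not be summable. This confirms a numerical prediction about the lemon billiards of Heller and Tomsovic, and gives a symmetric lemon with positive metric entropy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec.int}

Positive topological entropy says that a system has chaotic orbits, but these orbits may form a null set. Positive metric entropy and ergodicity concern typical orbits, and for a given convex billiard table they are much harder to establish. In this paper we determine which symmetric lemon billiards are ergodic.

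For $0<b<2$, let $\cQ(b)$ be the intersection of the unit disks centered at two points $O_\ell$ and $O_r$ with $|O_\ell O_r|=b$. Let $F_b$ be its billiard map and $\mu$ the Liouville probability measure. Heller and Tomsovic \cite{HT} introduced this family as a model in quantum chaos. Its phase portraits usually contain both islands and a chaotic sea. The table $\cQ(1)$ is an exception. Chen, Mohr, Zhang and Zhang \cite{CMZZ} found it numerically to be the only ergodic member of the family, and it has since been studied as ``the ergodic lemon billiard'' \cite{LLR}, without a proof of the following statement.

\begin{conjecture}\label{con.main}
The billiard map on $\cQ(1)$ is ergodic.
\end{conjecture}

The rigorous results on chaos in lemon billiards are of two kinds. For symmetric lemons, Jin and Zhang \cite{JZ} proved that the topological entropy is positive for all $b$ in an interval $(1.5,1.5+\delta_0)$ outside a discrete set. For asymmetric lemons, hyperbolicity was proved in \cite{BZZ,JZ21}, and Fan and Hasselblatt \cite{FH1,FH2} recently obtained the Bernoulli property. These asymmetric tables have one arc longer than a half circle and one almost flat arc; in \cite{FH2} the ratio of the radii exceeds $30000$. They are perturbations of a chaotic table of Bunimovich \cite{Bun}, a disk with a straight cut. Stable periodic orbits in nearby tables are constructed in \cite{Gri}. To our knowledge, no symmetric lemon was known to have positive metric entropy.

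We prove Conjecture \ref{con.main} in a stronger form.

\begin{theorem}\label{thm.main}
The billiard map $F_1$ on $\cQ(1)$ has nonzero Lyapunov exponents almost everywhere, and $(F_1,\mu)$ is Bernoulli. Its metric entropy satisfies
\[
h_\mu(F_1)\ge \frac{3(2-\sqrt3)}{4\pi}\log 2>0.044 .
\]
\end{theorem}

\begin{corollary}\label{cor.main}
\begin{enumerate}
\item For $0<b<2$, the billiard on $\cQ(b)$ is ergodic if and only if $b=1$.
\item Every orthonormal basis $(e_j)$ of Dirichlet eigenfunctions of $\cQ(1)$ has a subsequence of density one along which $|e_j|^2\,dx$ converges weakly to the normalized area.
\end{enumerate}
\end{corollary}

Numerical orbits on $\cQ(1)$ are very sticky \cite{LLR}. The next result shows that mixing is indeed slow.

\begin{theorem}\label{thm.slow}
There are a smooth function $f$ with $\int f\,d\mu=0$ and a constant $C>0$ such that
$\sum_{j=0}^{n-1}\big|\int f\cdot f\circ F_1^j\,d\mu\big|\ge C^{-1}(\log n)^2$ for all large $n$.
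\end{theorem}

The table $\cQ(1)$ has no small or large parameter. The defocusing condition of \cite{Bun,Woj86} fails along every chord that joins the two arcs. Moreover, the derivative of $F_1$ at the orbit of period $2$ is conjugate to a rotation by $\pi/2$, and typical orbits spend arbitrarily long times near this orbit. The new ingredient is the function
\[
G=\sin\psi\,\tan\phi ,
\]
where $\phi$ is the position on the arc and $\psi$ is the angle of reflection. We show that the billiard map tilts the level curves of $G$ always to the same side. This yields an invariant cone field in the sense of Wojtkowski \cite{Woj85}. As in \cite{BZZ}, definite expansion comes from consecutive reflections on one arc. As in \cite{FH2}, we pass from hyperbolicity to ergodicity by the local ergodic theorem of Del Magno and Markarian \cite{DM}, which extends that of Liverani and Wojtkowski \cite{LW}. The proof is not computer assisted. It uses $b=1$ in an essential way, and it does not decide whether $h_\mu(F_b)>0$ for $b\ne1$.

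\medskip
\noindent{\bf Organization of the paper.}
Section \ref{sec.pre} recalls invariant cones and the local ergodic theorem, and introduces coordinates on $\cQ(1)$. In Section \ref{sec.twist} we prove the twist property of the level curves of $G$. Section \ref{sec.alt} describes orbits that alternate between the two arcs, and contains the proof of Theorem \ref{thm.slow}. In Section \ref{sec.cone} we construct the cone field and prove hyperbolicity. Theorem \ref{thm.main} and Corollary \ref{cor.main} are proved in Section \ref{sec.erg}.

\section{Preliminaries}\label{sec.pre}

Throughout, $C$ denotes positive constants, and $A\asymp B$ means $C^{-1}B\le A\le CB$.

\subsection{Invariant cones}\label{sec.cones}
Let $A,B$ be transverse lines in a plane with an area form $\omega$. Write $\xi=\xi_A+\xi_B$ and set $V(\xi)=\omega(\xi_A,\xi_B)$. The associated cone is $\cK=\{V\ge0\}$, and the complementary cone is $\cK'=\{V\le0\}$.

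Suppose an area-preserving linear map $L$ sends a cone $\cK_0$ into a cone $\cK_1$. In area-preserving coordinates in which both forms are the product of the two coordinates, $\pm L$ has a matrix $(a_{ij})$ with nonnegative entries. Then $V_1(L\xi)\ge V_0(\xi)$ for all $\xi$, and
\begin{align}\label{eq.sigma}
\sigma(L):=\inf_{V_0(\xi)>0}\sqrt{V_1(L\xi)/V_0(\xi)}=\sqrt{a_{11}a_{22}}+\sqrt{a_{12}a_{21}}\ge1 .
\end{align}
The quantity $\sigma$ is supermultiplicative. The inverse $L^{-1}$ sends $\cK_1'$ into $\cK_0'$ and expands $-V$ by the same factor. See \cite{Woj85,LW}.

\subsection{The local ergodic theorem}\label{sec.let}
We state the theorem of \cite{DM} for surfaces, in the special case where all cone fields are restrictions of a single one.

Let $M$ be a compact Riemannian surface with boundary and corners. Let $\omega$ be an area form that degenerates only on $\pa M$, and $\mu$ the corresponding measure. A set is \emph{regular} if it is a finite union of compact $C^2$ arcs that meet only at endpoints. Let $\cS^\pm$ be regular sets meeting $\pa M$ only at endpoints, and put $\cR_1^\pm=\pa M\cup\cS^\pm$. Let $F:M\setminus\cR_1^+\to M\setminus\cR_1^-$ be a $C^2$ diffeomorphism that preserves $\omega$ and satisfies, for some $a>0$,
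\begin{align}\label{eq.KS}
\log^+\|DF^{\pm1}\|\in L^1(\mu),\qquad \|D^2F\|\le C\operatorname{dist}(\,\cdot\,,\cR_1^+\cup\cR_1^-)^{-a}.
\end{align}
Let $\cR_n^\pm$ be the closed set on which $F^{\pm n}$ is undefined. Suppose $\cK$ is a continuous invariant cone field, with form $V$, on an invariant open set $M_0\subset M\setminus\pa M$.

A point $z$ is \emph{sufficient} if there are integers $l$ and $N>0$, and a neighborhood $U\subset M_0\setminus\cR_N^-$ of $F^lz$, such that $\sigma(DF^N)>3$ on $F^{-N}U$. In this case there is an invariant set $\Lambda$, of full measure in $\bigcup_nF^nU$, whose points $w$ have stable and unstable manifolds $W^s_w$ and $W^u_w$. These are connected curves on which all forward, respectively backward, iterates are defined, and $FW^s_w\subset W^s_{Fw}$, $F^{-1}W^u_w\subset W^u_{F^{-1}w}$. After discarding a null set from $\Lambda$, they are tangent to $\cK'$ and $\cK$, respectively, at all of their points in $M_0$ \cite{DM}. An ergodic component of positive measure with nonzero exponents splits into finitely many cyclically permuted sets on which the return map is Bernoulli. These sets are called \emph{Bernoulli components}.

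\begin{proposition}\label{pro.let}\cite[Theorem 4.1]{DM}
Let $z$ be sufficient, with $l,N,U,\Lambda$ as above. Assume the following.
\begin{enumerate}[label=(L\arabic*)]
\item The sets $\cR_n^\pm$ are regular for all $n\ge1$.
\item For all $n\ge1$, the tangent lines of $\cR_n^-$ at points of $F^{-N}U$ lie in $\cK$, and those of $\cR_n^+$ at points of $U$ lie in $\cK'$.
\item For almost every $w\in\cS^-$ (with respect to arc length) and every $\alpha>0$, there are $n\geq1$ and a neighborhood $U'\subset M_0\setminus\cR_n^+$ of $w$ on which $V(DF^n\xi)\ge\alpha\|\xi\|^2$ for all $\xi\in\cK$. The same holds with $\cS^+,\cR_n^-,F^{-n},-V,\cK'$ in place of $\cS^-,\cR_n^+,F^n,V,\cK$.
\item There are $C,\eps>0$ with the following property for all $w\in\Lambda\cap U$ and $n\ge1$. If $\zeta\in W^u_w$ and $F^{-n}\zeta$ is $\eps$-close to $\cS^-$, then $\|DF^{-n}|_{T_\zeta W^u_w}\|\le C$. If $\zeta\in W^s_w$ and $F^{n}\zeta$ is $\eps$-close to $\cS^+$, then $\|DF^{n}|_{T_\zeta W^s_w}\|\le C$.
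\end{enumerate}
Then a neighborhood of $z$ is contained, up to a null set, in one Bernoulli component.
\end{proposition}

\subsection{The lemon table $\cQ(1)$}\label{sec.lemon}
From now on $F=F_1$. Put $O_\ell=0$ and $O_r=1$ in the complex plane. The right and left arcs are
\[
\Gamma_r=\{e^{i\phi}:|\phi|\le\tfrac\pi3\},\qquad \Gamma_\ell=\{1-e^{i\phi}:|\phi|\le\tfrac\pi3\}.
\]
For a collision at $e^{i\phi}\in\Gamma_r$, define $\psi\in[-\frac\pi2,\frac\pi2]$ by writing the incoming velocity as $e^{i(\phi+\psi)}$. The outgoing velocity is then $-e^{i(\phi-\psi)}$. The half-turn of the table carries these coordinates to $\Gamma_\ell$. Note that $\sin\psi$ is the signed distance from the center of the arc to the trajectory, which is the type of coordinate used in \cite{JZ}.

The phase space $M$ consists of two rectangles with the Euclidean metric, and $\omega=\cos\psi\,d\phi\wedge d\psi$. The map $F$ commutes with the half-turn and with $(\phi,\psi)\mapsto(-\phi,-\psi)$. Sets and functions that we define only for $\psi>0$ are extended by the latter symmetry. The involution $I(\phi,\psi)=(\phi,-\psi)$ satisfies $IFI=F^{-1}$.

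The \emph{slope} of a tangent vector $\xi=(\delta\phi,\delta\psi)$ is
\[
\kappa=-\delta\phi/\delta\psi\in\bR\cup\{\infty\}.
\]

A chord is \emph{sliding} if its ends are on the same arc, and \emph{crossing} otherwise. Along a sliding chord with $\psi>0$ we have
\begin{align}\label{eq.slide}
F(\phi,\psi)=(\phi+\pi-2\psi,\psi),\qquad \kappa\mapsto\kappa+2 .
\end{align}
Thus, for $\psi>0$, the outgoing chord is sliding if and only if $\psi>\frac\pi3+\frac\phi2$, and the incoming chord is sliding if and only if $\psi>\frac\pi3-\frac\phi2$. The singularity sets are the segments $\cS^\pm=\{\psi=\frac\pi3\pm\frac\phi2\}$. We will use three open subsets of the interior of $M$:
\begin{align*}
\Sigma&=\{\psi>\tfrac\pi3-\tfrac\phi2\}&&\text{(the incoming chord is sliding)},\\
E&=\{\tfrac\pi3+\tfrac\phi2<\psi<\tfrac\pi3-\tfrac\phi2\}&&\text{(only the outgoing chord is sliding)},\\
H&=\{|\psi|<\tfrac\pi3-\tfrac{|\phi|}2\}&&\text{(both chords are crossing)}.
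\end{align*}
A maximal sequence of two or more consecutive collisions on one arc is a \emph{run}. Every run is finite. Its first collision lies in $E$ and has $\phi\psi<0$, and its last collision has $\phi\psi>0$. Note that $|\psi|<\frac\pi3$ on $H$ and $|\psi|\ge\frac\pi6$ outside $H$.

Consider a crossing chord from $(\phi_0,\psi_0)$ on $\Gamma_\ell$ to $(\phi_1,\psi_1)$ on $\Gamma_r$; the other case follows by the half-turn. Its length $\tau$ and direction $\beta\in(-\frac\pi2,\frac\pi2)$ satisfy $\tau e^{i\beta}=e^{i\phi_0}+e^{i\phi_1}-1$. Therefore
\begin{align}\label{eq.cross}
\beta=\phi_0-\psi_0=\phi_1+\psi_1,\qquad \sin\psi_1=\sin\psi_0+\sin\beta .
\end{align}
Put $d_i=\cos\psi_i$ and $c=\cos\beta$. Differentiating \eqref{eq.cross}, we get
\[
\delta\beta=-(1+\kappa_0)\delta\psi_0=(1-\kappa_1)\delta\psi_1,\qquad d_1\delta\psi_1=d_0\delta\psi_0+c\,\delta\beta .
\]
Hence slopes are transformed by the M\"obius map
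\begin{align}\label{eq.h}
\kappa_1=h(\kappa_0)=1-\frac{d_1(1+\kappa_0)}{c(1+\kappa_0)-d_0}.
\end{align}
This map is increasing on each side of its pole $\kappa_*=d_0/c-1$, and $h(\infty)=1-d_1/c$.

At a given collision we write $d=\cos\psi$, $c_+=\cos(\phi-\psi)$ and $c_-=\cos(\phi+\psi)$. When the outgoing or incoming chord is crossing, $c_+$ or $c_-$, respectively, is its value of $c$. The convexity of the secant function gives
\begin{align}\label{eq.sec}
\frac1{c_+}+\frac1{c_-}\ge\frac2d\qquad\text{on }H .
\end{align}

Finally, $F$ is semialgebraic in the coordinates $\tan\frac\phi2$, $\tan\frac\psi2$. So \eqref{eq.KS} follows from the {\L}ojasiewicz inequality.

\section{A foliation twisted by the billiard map}\label{sec.twist}

Let $G=\sin\psi\tan\phi$. A collision is \emph{positive} or \emph{negative} according to the sign of $G$. For $\psi\neq0$ the level curves of $G$ have slope
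\begin{align}\label{eq.k}
k=\sin\phi\cos\phi\cot\psi,\qquad\text{and}\qquad |k|\le\tfrac{\sqrt3}2\ \text{ outside }H .
\end{align}

We parametrize crossing chords by $x=\tan\frac{\phi_0}2$ and $y=\tan\frac{\phi_1}2$, which range over the square $x^2,y^2<\frac13$. Put
\[
q=xy,\qquad s=x^2+y^2,\qquad T=(1+3q)^2+(x+y)^2,\qquad N=1+s+q^2 .
\]

\begin{lemma}\label{lem.G}
The values of $G$ at the start and at the end of a crossing chord are
\[
G_0=-\frac{4q}{\sqrt{TN}}\Big(1+\frac{2q}{1-x^2}\Big),\qquad
G_1=\frac{4q}{\sqrt{TN}}\Big(1+\frac{2q}{1-y^2}\Big).
\]
Both factors in parentheses are positive.
\end{lemma}

\begin{proof}
We have
\[
\tau e^{i\beta}=\frac{1+3q+i(x+y)}{(1-ix)(1-iy)},
\]
so $\tau^2=T/N$. Multiply by $e^{-i\phi_0}$ or by $e^{-i\phi_1}$, and take imaginary parts. This gives
\[
\sin\psi_0=-\frac{2y(1+2q-x^2)}{\sqrt{TN}},\qquad \sin\psi_1=\frac{2x(1+2q-y^2)}{\sqrt{TN}} .
\]
Now use $\tan\phi_0=2x/(1-x^2)$ and $\tan\phi_1=2y/(1-y^2)$. Positivity follows from $x^2,y^2,|q|<\frac13$.
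\end{proof}

A crossing chord with $q<0$ stays on one side of the axis $O_\ell O_r$, and we call it \emph{lateral}. It goes from a positive collision to a negative one and preserves the sign of $\psi$. A crossing chord with $q>0$ meets the axis, and we call it \emph{diagonal}. It goes from a negative collision to a positive one and reverses the sign of $\psi$. The chords with $q=0$ join points of the invariant null set
\[
\cP=\{\psi=0\}\cup\{\phi=0,\ |\psi|\le\tfrac\pi3\}.
\]
This set contains the orbit of period $2$ and two families of orbits of period $4$, which run along radii through $O_\ell$ or $O_r$. We put $M_0=M\setminus(\pa M\cup\cP)$.

The following proposition is the key step of the paper.

\begin{proposition}\label{pro.twist}
Consider a crossing chord with $q\ne0$, and let $k_0,k_1$ be the values of $k$ at its start and its end. Then $h(k_0)>k_1$. Moreover, $k_0>\kappa_*$ if the chord is lateral, and $k_0<\kappa_*$ if it is diagonal.
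\end{proposition}

\begin{proof}
\noindent{\bf Step 1.} We show that $dG_0\wedge dG_1\ne0$ whenever $q\ne0$. Write $\log|G_i|=m+g_i$, where
\[
m=\log\frac{4|q|}{\sqrt{TN}},\qquad g_0=\log\Big(1+\frac{2q}{1-x^2}\Big),\qquad g_1=\log\Big(1+\frac{2q}{1-y^2}\Big).
\]
We use the vector fields $X=\frac12(x\pa_x+y\pa_y)$ and $Y=x\pa_x-y\pa_y$, and the notation
\[
\Delta=x^2-y^2,\qquad P_0=(1-x^2)(1-x^2+2q),\qquad P_1=(1-y^2)(1-y^2+2q),\qquad a_i=\frac{2q}{P_i}.
\]
Since $T=1+8q+9q^2+s$, differentiation gives
\begin{gather*}
Xm=A:=\frac12\Big(\frac{1-9q^2}{T}+\frac{1-q^2}{N}\Big),\qquad Ym=-\Delta B,\qquad B:=\frac1T+\frac1N,\\
Xg_i=a_i,\qquad Yg_0=2x^2a_0,\qquad Yg_1=-2y^2a_1 .
\end{gather*}
Hence the determinant $X(m+g_0)\,Y(m+g_1)-Y(m+g_0)\,X(m+g_1)$ equals
\[
-2A(x^2a_0+y^2a_1)-\Delta B(a_0-a_1)-2s\,a_0a_1=-\frac{2q}{P_0P_1}\,J,
\]
where $J=2A(x^2P_1+y^2P_0)+\Delta B(P_1-P_0)+4qs$. Expanding $P_0$ and $P_1$, we obtain
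\begin{align}\label{eq.J}
J=2A(1+q)\big((1+q)s-4q^2\big)+B\Delta^2(2+2q-s)+4qs .
\end{align}
The first term is positive and the second is nonnegative. So $J>0$ when $q>0$.

Now let $q=-t$ with $0<t<\frac13$. Put
\[
e=1-3t,\qquad \alpha=(x+y)^2=s-2t,\qquad \gamma=(x-y)^2=\alpha+4t .
\]
Then $T=e^2+\alpha$, $\Delta^2=\alpha\gamma$, $2+2q-s=2-\gamma$, and $(1+q)s-4q^2=2te+(1-t)\alpha$. We have $\gamma<\frac43$. Also $(\frac13-x^2)(\frac13-y^2)>0$ gives $\alpha<e^2/3$. In \eqref{eq.J}, discard the nonnegative terms that contain $1/N$, and the contribution of $(1-t)\alpha$. This leaves
\[
J\ge\frac{2t(1+3t)(1-t)\,e^2+\gamma(2-\gamma)\,\alpha}{e^2+\alpha}-8t^2-4t\alpha .
\]
Observe that
\[
2t(1+3t)(1-t)=8t^2+2te(1+t),\qquad \gamma(2-\gamma)\ge\tfrac23\gamma\ge\tfrac83t\ge8t^2 .
\]
Therefore
\[
J\ge 2te\,\frac{e^2}{e^2+\alpha}-4t\alpha\ge\tfrac32te-\tfrac43te^2>0 .
\]

\noindent{\bf Step 2.} By Step 1, $DF$ never sends $\ker dG$ to $\ker dG$ along a crossing chord with $q\ne0$. That is, $h(k_0)\ne k_1$. By \eqref{eq.h}, the continuous function
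\[
W=c(1+k_0)(1-k_1)-d_0(1-k_1)-d_1(1+k_0)
\]
therefore has no zero in any of the four open quadrants of the square. For $k_0\ne\kappa_*$ it equals $c(k_0-\kappa_*)(h(k_0)-k_1)$. By symmetry, it suffices to find its sign in the two quadrants with $x>0$.

For $y=-x$ we have $\beta=0$, $d_0=d_1$ and $k_0=-k_1=d_0^2$. So $W=(1+d_0^2)(1-d_0)^2>0$. Hence $W>0$ on all lateral chords. On such a chord $k_0>0>k_1$, so $W>0$ forces $c(1+k_0)>d_0$. Thus $k_0>\kappa_*$, and then $h(k_0)>k_1$.

For $y=x\to1/\sqrt3$ we have $c\to0$, $d_i\to\frac{\sqrt3}2$ and $k_1=-k_0\to\frac34$. So $W\to-\frac{\sqrt3}4$. Hence $W<0$ on all diagonal chords. On such a chord $\phi_0\psi_0<0$, so $|\beta|>|\psi_0|$ and $k_0<0<\kappa_*$. Again $h(k_0)>k_1$.
\end{proof}

\section{Orbits that alternate between the two arcs}\label{sec.alt}

Consider a collision $(\phi,\psi)$, and let $\psi_+$ and $\psi_-$ be the angles at the next and the previous collisions. If the corresponding chord is crossing, \eqref{eq.cross} gives
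\begin{align}\label{eq.pm}
\sin\psi_\pm=\pm2\sin\tfrac\phi2\,\cos(\psi\mp\tfrac\phi2).
\end{align}

Along a sequence of crossing chords in $M_0$, positive and negative collisions alternate. Denote the positive ones by $(\phi_j,\psi_j)$. Denote by $(\phi_j',\psi_j')$ the negative collision that follows $(\phi_j,\psi_j)$. Put $u_j=|\sin\psi_j|$ and $v_j=|\sin\psi_j'|$.

\begin{lemma}\label{lem.uv}
If $(\phi_j,\psi_j)\in H$, then $|\phi_j|\asymp v_j$ and $v_j-v_{j-1}\asymp u_jv_j^2$. If $(\phi_j',\psi_j')\in H$, then $|\phi_j'|\asymp u_j$ and $u_j-u_{j+1}\asymp u_j^2v_j$. Consequently
\begin{align}\label{eq.sum}
\sum_j|\phi_j\psi_j|(\phi_j^2+\psi_j^2)\le C,
\end{align}
where the sum is over the positive collisions of any orbit segment in $H$. All constants are absolute.
\end{lemma}

\begin{proof}
Under the respective hypotheses, \eqref{eq.pm} gives
\begin{align*}
v_j-v_{j-1}&=2u_j(1-\cos\phi_j),& v_j+v_{j-1}&=2|\sin\phi_j|\cos\psi_j,\\
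u_j-u_{j+1}&=2v_j(1-\cos\phi'_j),& u_j+u_{j+1}&=2|\sin\phi'_j|\cos\psi'_j .
\end{align*}
So $v_j$ increases and $u_j$ decreases. Since $\cos\psi>\frac12$ on $H$, the first two assertions follow. Each term of \eqref{eq.sum} is at most $C(u_jv_j^2+u_j^2v_j)$. Apart from at most one last term, this is bounded by a telescoping sum of numbers $u_j,v_j\in[0,1]$.
\end{proof}

\begin{lemma}\label{lem.escape}
Let $z\in M_0$. If the forward orbit of $z$ is defined for all times, then it visits $E$ and $\Sigma$ infinitely often. The same holds for the backward orbit.
\end{lemma}

\begin{proof}
Runs are finite, so it suffices to show that no forward orbit in $M_0$ stays in $H$. Suppose one does. Since $v_j\ge v_0>0$, Lemma \ref{lem.uv} gives $\sum u_j<\infty$. It also gives $u_{j+1}\ge u_j-Cu_j^2$, so that $1/u_{j+1}\le1/u_j+2C$ for large $j$. Then $\sum u_j=\infty$, a contradiction. The backward statement follows by applying $I$.
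\end{proof}

Orbits do leave $H$, but this can take a long time.

\begin{proof}[Proof of Theorem \ref{thm.slow}]
Let $\eps=\eta\,n^{-1}\log n$, where $\eta>0$ is a small constant and $n$ is large. The set
\[
A_n=\{\eps^{1/2}\le\psi\le\eps^{1/4},\ 0<\phi\psi\le\eps\}
\]
has measure $\mu(A_n)\asymp\eps\log(1/\eps)\asymp n^{-1}(\log n)^2$.

Follow an orbit from $A_n$ for at most $n$ steps, as long as $|G|\le3\eps$ and $|\phi|,|\psi|\le\eps^{1/5}$. By Lemma \ref{lem.uv}, $u_j\le\eps^{1/4}$ and $v_j\le(1+C\eps)v_{j-1}$. Hence $v_j\le\eps^{1/2}n^{C\eta}\le\eps^{1/4}$ if $\eta$ is small. By Lemma \ref{lem.G}, each step changes $\log|G|$ by $O(|q|s)=O(\eps^{7/5})$, and $n\eps^{7/5}\to0$. So neither constraint is violated, and the first $n$ iterates stay within $O(\eps^{1/4})$ of the orbit of period $2$.

Choose a smooth $f$ with mean zero that equals $1$ near this orbit. Then
\[
n^2\mu(A_n)\le\int\Big(\sum_{j=0}^{n-1}f\circ F^j\Big)^2d\mu\le2n\sum_{j=0}^{n-1}\Big|\int f\cdot f\circ F^j\,d\mu\Big| . \qedhere
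\]
\end{proof}

\section{Invariant cones and hyperbolicity}\label{sec.cone}

\begin{definition}\label{def.cone}
For a point of $M_0$ with $\psi>0$, put $\bar k=\infty$ if $\phi\ge0$ or $\psi\ge\frac\pi3-\frac\phi2$. Otherwise put
\[
\bar k=1-\frac d{c_-}+\frac{\max\{0,\ \psi-\frac\pi3-\frac\phi2\}}{\frac\pi3-\frac\phi2-\psi}.
\]
Let $\cK$ be the cone of vectors with slope in $[k,\bar k]$, and let $V$ be its form.
\end{definition}

In the second case the incoming chord is lateral. So Proposition \ref{pro.twist} gives $k<h(\infty)=1-d/c_-\le\bar k$, and the cone is well defined. The last term in $\bar k$ is nonzero only on $E$, and it tends to $+\infty$ at $\cS^-\cap\{\phi<0\}$. Therefore $\cK$ is continuous on $M_0$. To summarize:
\begin{itemize}
\item at positive collisions, on $\Sigma$ and on $\cS^-$, we have $\cK=[k,\infty]$;
\item at negative collisions in $H$, we have $\cK=[k,1-d/c_-]$;
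\item on $E$, we have $\cK\supset[k,1-d/c_-]$.
\end{itemize}
On $\Sigma$ the form is
\begin{align}\label{eq.V}
V(\xi)=-\cos\psi\;\delta\psi\,(\delta\phi+k\,\delta\psi)=\cos\psi\,(\delta\psi)^2(\kappa-k),\qquad\text{so}\quad |V(\xi)|\le2\|\xi\|^2 .
\end{align}

\begin{proposition}\label{pro.cone}
The cone field $\cK$ is invariant. If $Fz\in E$, then $D_zF^2$ sends $\cK(z)\setminus\{0\}$ into the interior of $\cK(F^2z)$, and $\sigma(D_zF^2)>\sqrt2$.
\end{proposition}

\begin{proof}
We check the three types of chords.

A sliding chord starts outside $H$, where $k>-1$. By \eqref{eq.slide}, it sends $\cK$ into $(1,\infty]$. This is contained in $\cK$ at the end of the chord, which lies in $\Sigma$.

A lateral chord starts with the cone $[k_0,\infty]$. By Proposition \ref{pro.twist}, this interval does not contain the pole of $h$, and its image is $[h(k_0),1-d_1/c]\subset(k_1,1-d_1/c]$.

A diagonal chord starts at a negative collision, which must lie in $H$. By \eqref{eq.sec}, the cone there is $[k_0,1-d/c_-]\subset[k_0,d/c_+-1]=[k_0,\kappa_*]$. By Proposition \ref{pro.twist}, its image lies in $(k_1,\infty]$. The chord ends at a positive collision, so this proves invariance.

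Let $Fz\in E$. The chord from $z$ to $Fz$ is lateral. So the image of $\cK(z)$ has slopes in $(-\frac{\sqrt3}2,1)$ at $Fz$, and in $(2-\frac{\sqrt3}2,3)$ at $F^2z$. The cone at $F^2z$ is $[k,\infty]$ with $k\le\frac{\sqrt3}2$. Hence the matrix $(a_{ij})$ of Section \ref{sec.cones} has positive entries, and
\[
\frac{a_{11}a_{22}}{a_{12}a_{21}}\le\frac{3-k}{2-\frac{\sqrt3}2-k}\le\frac{3-\frac{\sqrt3}2}{2-\sqrt3}<8 .
\]
Its determinant is $1$, so $a_{12}a_{21}>\frac17$. By \eqref{eq.sigma}, $\sigma>(\sqrt8+1)/\sqrt7>\sqrt2$.
\end{proof}

\begin{corollary}\label{cor.hyp}
For almost every $z$, the larger Lyapunov exponent satisfies $\lambda(z)\ge\frac12\nu(z)\log2>0$, where $\nu(z)$ is the frequency of the visits of the orbit of $z$ to $E$.
\end{corollary}

\begin{proof}
Almost every orbit visits $E$ by Lemma \ref{lem.escape}. So $\nu>0$ almost everywhere, by Birkhoff's theorem. Visits to $E$ are at least two steps apart. By Proposition \ref{pro.cone}, each of them at least doubles $V$ on $\cK$. Now apply \eqref{eq.V} at the times when the orbit is in $\Sigma$.
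\end{proof}

Vectors in $\cK$ can shrink a great deal while an orbit passes near the orbit of period $2$. The next result says that this loss is recovered by the time the orbit slides again.

\begin{proposition}\label{pro.nc}
There is a constant $C$ such that $\|\xi\|\le C\|DF^n\xi\|$ whenever $w\in M_0$, $\xi\in\cK(w)$, $n\ge0$ and $F^nw\in\Sigma$.
\end{proposition}

\begin{proof}
Along a sliding chord, $\delta\psi$ is constant and $\kappa>-1$ is replaced by $\kappa+2$. So the norm does not decrease. We may therefore assume that the outgoing chord at $w$ is crossing and that $n\ge1$. Let $w'$ be the first point of $E$ on the orbit of $w$, and let $\xi'=(\delta\phi',\delta\psi')$ be the image of $\xi$ there.

\medskip
\noindent{\bf Step 1.} We claim that $\|\xi\|\le C|\delta\psi'|$. At each negative collision from $w$ to $w'$, measure the image of $\xi$ by
\[
Z=|\delta(\sin\psi)|/|\sin\psi| .
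\]
At $w'$ we have $Z\le\sqrt3\,|\delta\psi'|$. So it suffices to bound $\|\xi\|$ by the first value of $Z$, and to show that $Z$ can drop only by a bounded factor in total.

Suppose $w$ is negative. Then $w\in H$ and $c_-\ge\frac12$. So $|\kappa|\le\max\{|k|,1\}\le1/|\sin\psi|$, which gives $\|\xi\|\le4Z$.

Next consider a positive collision, say with $\phi,\psi>0$, and let $Z_+$ be the value of $Z$ at the next collision. Define
\[
\rho(\phi,\psi)=\cos\phi\cos\psi\cos(\phi-\psi)+\frac{\sin\psi\,\sin(\psi-\frac\phi2)}{\cos\frac\phi2}.
\]
By \eqref{eq.cross} and \eqref{eq.k}, for a vector of slope $\kappa\ge k$ we have
\begin{align}\label{eq.rho+}
|\delta(\sin\psi_+)|=|\delta\psi|\big(c_+(\kappa+1)-d\big),\qquad c_+(k+1)-d=\frac{\sin\phi}{\sin\psi}\,\rho(\phi,\psi).
\end{align}
(For $\kappa=\infty$, read $\kappa|\delta\psi|$ as $|\delta\phi|$.) The function $\rho$ is positive on the compact set $\{0\le\phi\le\frac\pi3,\ 0\le\psi\le\frac\pi3+\frac\phi2\}$. Indeed, for $\psi\ge\frac\phi2$ its two terms are nonnegative and do not vanish together. For $\psi<\frac\phi2$ the first term is at least $\frac{\sqrt3}8$, and the second is at least $-\sin^2\frac\pi{12}/\cos\frac\pi6>-0.08$.

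By \eqref{eq.pm}, $|\sin\psi_+|\le\phi$. So \eqref{eq.rho+} gives $|\delta\psi|\le CZ_+$. It also gives $c_+|\delta\phi|\le Z_++|\delta\psi|$, and $c_+\ge\frac12$. Hence $\|\xi\|\le CZ_+$ if $w$ is positive.

Now let the positive collision lie between two negative ones on our orbit segment. Then it belongs to $H$. Let $Z_-$ be the previous value of $Z$. As above,
\[
|\delta(\sin\psi_-)|=|\delta\psi|\big(c_-(\kappa-1)+d\big),\qquad c_-(k-1)+d=\frac{\sin\phi}{\sin\psi}\,\rho(\phi,-\psi).
\]
By \eqref{eq.sec}, the ratio $\big(c_+(\kappa+1)-d\big)/\big(c_-(\kappa-1)+d\big)$ is nondecreasing for $\kappa\ge0$. Using $\kappa\ge k$ and \eqref{eq.pm}, we get
\[
\frac{Z_+}{Z_-}\ge\frac{r(\phi,\psi)}{r(\phi,-\psi)},\qquad\text{where}\quad r(\phi,\psi)=\frac{\rho(\phi,\psi)}{\cos(\psi-\frac\phi2)} .
\]
The function $r$ is smooth and positive on $\overline H$. (Where $\phi\psi\le0$, the two terms of $\rho$ are again nonnegative and do not vanish together.) It satisfies $r(-\phi,-\psi)=r(\phi,\psi)$, and
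\[
r=1-\tfrac78\phi^2+\tfrac12\psi^2+O(\phi^4+\psi^4).
\]
So $\log r(\phi,\psi)-\log r(\phi,-\psi)$ is odd in each variable and has no $\phi\psi$ term. It is therefore $O\big(|\phi\psi|(\phi^2+\psi^2)\big)$ on $\overline H$. By \eqref{eq.sum}, the product of the ratios $Z_+/Z_-$ is bounded below by an absolute positive constant. This proves the claim.

\medskip
\noindent{\bf Step 2.} If $F^nw$ belongs to the run that starts at $w'$, then $\|DF^n\xi\|\ge|\delta\psi'|$ and we are done. Otherwise let $m\ge2$ be the number of collisions in this run. Each of its chords subtends the angle $\pi-2|\psi|$, and $(m+1)(\pi-2|\psi|)>\frac{2\pi}3$ by maximality. So $\cos\psi\ge\frac2{3(m+1)}$. At the last collision of the run, $\kappa-k\ge2(m-1)-\sqrt3\ge\frac m8$. By \eqref{eq.V}, we have $V\ge(\delta\psi')^2/18$ there. Since $V$ does not decrease afterwards, \eqref{eq.V} gives
\[
2\|DF^n\xi\|^2\ge V(DF^n\xi)\ge(\delta\psi')^2/18 .
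\]
Together with Step 1, this completes the proof.
\end{proof}

\section{Ergodicity and the Bernoulli property}\label{sec.erg}

\subsection{The singularity curves}
We have $\cR_n^-=\pa M\cup\bigcup_{j<n}F^j\cS^-$ and $\cR_n^+=I\cR_n^-$, where each map is applied on its domain.

\begin{lemma}\label{lem.align}
In $M_0$, the curves $F^j\cS^-$ are tangent to the interior of $\cK$, and the curves $F^{-j}\cS^+$ are tangent to the interior of $\cK'$, for all $j\ge0$. Only countably many points of $M_0$ have both a singular future and a singular past.
\end{lemma}

\begin{proof}
The segments $\cS^-$ have slope $2$, and $\cK=[k,\infty]$ with $k<1$ on them. The segments $\cS^+$ have slope $-2$, and $k>-1$ on them. The first assertion now follows from the monotonicity of $V$. A point with a singular future and a singular past is a transverse intersection of some $F^i\cS^-$ and $F^{-j}\cS^+$. Such intersections are isolated.
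\end{proof}

\begin{lemma}\label{lem.reg}
The sets $\cR_n^\pm$ are regular.
\end{lemma}

\begin{proof}
It suffices to treat $\cR_n^-$. This closed semialgebraic set is the union of $\pa M$ and finitely many arcs $F^j\gamma$, where $\gamma\subset\cS^-$ is an open interval on which $F^j$ is defined. We show that each arc extends to its endpoints as a nonsingular analytic arc. Subdividing the arcs at finitely many points then proves the lemma.

Follow an end of $\gamma$ through the $j$ steps. A sliding step is affine. For a crossing step, \eqref{eq.cross} defines a local analytic diffeomorphism near the limit point, unless $\cos\psi_0\cos\psi_1=0$ there. By strict convexity, an exceptional limit chord has length zero and lies at a corner. Up to symmetry, there are two cases.

(a) The limit chord starts at $(\phi_0,\psi_0)=(\frac\pi3,\frac\pi2)$. By \eqref{eq.slide}, the $j$ preimages of a point close to this one are also close to it, so they are not on $\cS^-$. Hence this case does not occur.

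(b) The limit chord starts at $(\phi_0,\psi_0)=(\frac\pi3,\frac\pi6)$ and ends at $(-\frac\pi3,\frac\pi2)$. Near its starting point, $\cK=[k,\infty]$ with $k$ close to $\frac34$. By Lemma \ref{lem.align}, the arc is transverse to $\{\phi_0=\frac\pi3\}$, and we may parametrize it analytically by $a=\frac\pi3-\phi_0\ge0$. By \eqref{eq.pm},
\[
\sin\psi_1=1-\tfrac{\sqrt3}2a+O(a^2).
\]
So $\psi_1$ is an analytic function of $\sqrt a$ with nonzero derivative at $0$. The coordinate $\phi_1=\phi_0-\psi_0-\psi_1$ is also analytic in $\sqrt a$. The image is thus a nonsingular analytic arc. Near its endpoint, all the remaining steps are sliding.
\end{proof}

\subsection{Local ergodicity}

\begin{proposition}\label{pro.local}
Suppose that the forward or the backward orbit of $z\in M_0$ is defined for all times. Then a neighborhood of $z$ is contained, up to a null set, in one Bernoulli component.
\end{proposition}

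\begin{proof}
By Lemma \ref{lem.escape}, we can choose integers $l$, $N>0$ and $j\ge1$ with the following properties. The orbit of $z$ is defined from time $l-N$ to time $l+j$. It visits $E$ at least four times strictly between the times $l-N$ and $l$. Finally, $F^lz\in\Sigma$, and $j$ is the first return time of $F^lz$ to $\Sigma$.

Let $U\subset\Sigma\setminus(\cR_N^-\cup\cR_j^+)$ be a small disk around $F^lz$, so that all of its points have the same itinerary for these times. By Proposition \ref{pro.cone}, $\sigma(DF^N)>4$ on $F^{-N}U$. So $z$ is sufficient. Conditions (L1) and (L2) follow from Lemmas \ref{lem.reg} and \ref{lem.align}. It remains to check (L3) and (L4).

\medskip
\noindent{\bf Condition (L3).} By Lemma \ref{lem.align}, all but countably many $w\in\cS^-$ lie in $M_0$ and have a nonsingular future. Such an orbit visits $E$ infinitely often. Just after one visit, say at time $n_0$, the image of $\cK(w)$ lies strictly inside $\cK$. By compactness and continuity, $V(DF^{n_0}\xi)\ge C^{-1}\|\xi\|^2$ for all $\xi\in\cK$ at all points near $w$. Each later visit doubles the left side. Given $\alpha$, take enough visits, and shrink the neighborhood of $w$ so that all of its points make them. The argument for $\cS^+$ is the same, using the last statement of Section \ref{sec.cones}.

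\medskip
\noindent{\bf Condition (L4).} We prove both bounds for all $n$, with no condition on the distance to $\cS^\pm$. Let $w\in\Lambda\cap U$. The curve $W^u_w$ is connected and avoids $\cR_1^-\supset\pa\Sigma$. So $W^u_w\subset\Sigma$. Its preimages are tangent to $\cK$, and the first bound follows from Proposition \ref{pro.nc}.

Now let $\zeta\in W^s_w$, let $\xi_0$ be tangent to $W^s_w$ at $\zeta$, and put $\xi_n=DF^n\xi_0$. The curve $W^s_w$ is connected and avoids all the sets $\cR_n^+$, so $\zeta$ has the same forward itinerary as $w$. In particular, $\zeta\in M_0$, and $j$ is the first positive time at which its orbit is in $\Sigma$.

Suppose $F^{n+1}\zeta\in\Sigma$. Since $\xi_{n+1}\in\cK'$, its slope is less than $1$ or infinite. By \eqref{eq.slide}, the slope of $\xi_n$ is less than $-1$ or infinite. So $DI\xi_n$ has slope in $(1,\infty]$ at the point $IF^n\zeta\in\Sigma$, and it belongs to $\cK$. This happens for arbitrarily large $n$. Since $IFI=F^{-1}$ and $\cK$ is invariant, it follows that $DI\xi_n\in\cK$ for every $n\ge0$. Apply Proposition \ref{pro.nc} to the orbit from $IF^n\zeta$ to $IF^{j-1}\zeta\in\Sigma$. We get
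\[
\|\xi_n\|\le C\|\xi_{j-1}\|\qquad\text{for all }n\ge j-1 .
\]

It remains to control the first $j-1$ steps, which are crossing. All but the last of them end in $H$, where $\cos\psi>\frac12$. For these steps, \eqref{eq.cross} gives $\|DF\|\le C$. After the last one, the two components of $\xi_{j-1}$ have the same sign, as we saw above. So $\|\xi_{j-1}\|\le|\delta\beta|\le\sqrt2\,\|\xi_{j-2}\|$, by \eqref{eq.cross}. Hence $\|\xi_n\|\le C^j\|\xi_0\|$ for all $n\geq 0$, with an absolute constant $C$. Since $j$ depends only on $U$, this proves (L4).

The result now follows from Proposition \ref{pro.let}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm.main}]
The Lyapunov exponents are nonzero by Corollary \ref{cor.hyp}. The set $M_0$ has full measure. It has four connected components, one for each arc and each sign of $\psi$. Each of them stays connected when a countable set is removed. So, by Lemma \ref{lem.align} and Proposition \ref{pro.local}, each of them lies in a single Bernoulli component, up to a null set.

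Sliding chords send an open subset of each component of $M_0$ into the same component. Hence each of these Bernoulli components is $F$-invariant. Open sets of lateral chords connect components on different arcs with the same sign of $\psi$. Open sets of diagonal chords connect components on different arcs with opposite signs of $\psi$. So the four Bernoulli components coincide, and $(F,\mu)$ is Bernoulli.

By ergodicity, $\nu=\mu(E)$ almost everywhere. The total $\omega$-area of $M$ is $\frac{8\pi}3$, and $E$ consists of four congruent triangles. Therefore
\[
\mu(E)=\frac3{2\pi}\int_{-\pi/3}^0\Big(\sin\big(\tfrac\pi3-\tfrac\phi2\big)-\sin\big(\tfrac\pi3+\tfrac\phi2\big)\Big)d\phi=\frac{3(2-\sqrt3)}{2\pi}.
\]
Pesin's formula $h_\mu(F)=\int\lambda\,d\mu$ holds for this billiard \cite{KS}. The entropy bound now follows from Corollary \ref{cor.hyp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.main}]
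The billiard flow is a suspension over the billiard map, so one is ergodic if and only if the other is. Part (2) follows from Theorem \ref{thm.main} and the theorem of Zelditch and Zworski \cite{ZZ}, which gives this conclusion for every compact domain with piecewise smooth boundary and ergodic billiard flow.

For (1), it remains to see that the orbit of period $2$ is nonlinearly stable when $b\ne1$. This is known \cite{KP,JZ22}, and we recall the computation. Identify the two arcs by the half-turn, and put $p=\sin\psi$ and $\beta=\phi+\psi$. Near the orbit, the billiard map is the odd symplectic map
\[
\beta'=\beta-2\arcsin p,\qquad p'=p+b\sin\beta' .
\]
Its linear part has trace $2-2b$ and preserves $b\beta^2-2b\beta p+2p^2$. It is elliptic, and for $b\ne1$ its eigenvalues are not fourth roots of unity. There are no quadratic terms, so the Birkhoff normal form exists up to order three, also when the eigenvalues are cube roots of unity.

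The map is the composition of the time-one flows of $p^2+\frac1{12}p^4+\cdots$ and $\frac b2\beta^2-\frac b{24}\beta^4+\cdots$. So its first twist coefficient is a nonzero multiple of the mean of $\frac1{12}p^4-\frac b{24}\beta^4$ over an invariant ellipse. On such an ellipse the squared amplitudes of $p$ and $\beta$ are in the ratio $b:2$. The mean is therefore a positive multiple of $b(b-2)\ne0$. By Moser's twist theorem \cite{Mos}, the orbit has arbitrarily small invariant neighborhoods. Hence $F_b$ is not ergodic.
\end{proof}

\begin{thebibliography}{CMZZ}

\bibitem[Bun]{Bun} L. A. Bunimovich, \emph{On the ergodic properties of nowhere dispersing billiards}, Comm. Math. Phys. 65 (1979), 295--312.

\bibitem[BZZ]{BZZ} L. A. Bunimovich, H.-K. Zhang and P. Zhang, \emph{On another edge of defocusing: hyperbolicity of asymmetric lemon billiards}, Comm. Math. Phys. 341 (2016), 781--803.

\bibitem[CMZZ]{CMZZ} J. Chen, L. Mohr, H.-K. Zhang and P. Zhang, \emph{Ergodicity of the generalized lemon billiards}, Chaos 23 (2013), 043137.

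\bibitem[DM]{DM} G. Del Magno and R. Markarian, \emph{A local ergodic theorem for non-uniformly hyperbolic symplectic maps with singularities}, Ergodic Theory Dynam. Systems 33 (2013), 983--1007; arXiv:1010.1229.

\bibitem[FH1]{FH1} W. Fan and B. Hasselblatt, \emph{Uniformly hyperbolic strictly convex billiards}, arXiv:2610.26441.

\bibitem[FH2]{FH2} W. Fan and B. Hasselblatt, \emph{Strictly convex ergodic billiards}, arXiv:2610.28247; announced in Math. Res. Rep. 7 (2026), 71--79.

\bibitem[Gri]{Gri} A. Grigo, \emph{Existence of stable periodic orbits in billiards close to lemon and moon billiards}, arXiv:2603.00275.

\bibitem[HT]{HT} E. J. Heller and S. Tomsovic, \emph{Postmodern quantum mechanics}, Physics Today 46 (1993), no. 7, 38--46.

\bibitem[JZ]{JZ} X. Jin and P. Zhang, \emph{Homoclinic and heteroclinic intersections for lemon billiards}, arXiv:2203.06477.

\bibitem[JZ21]{JZ21} X. Jin and P. Zhang, \emph{Hyperbolicity of asymmetric lemon billiards}, Nonlinearity 34 (2021), 92--117.

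\bibitem[JZ22]{JZ22} X. Jin and P. Zhang, \emph{Birkhoff normal form and twist coefficients of periodic orbits of billiards}, Nonlinearity 35 (2022).

\bibitem[KP]{KP} S. Oliffson Kamphorst and S. Pinto-de-Carvalho, \emph{The first Birkhoff coefficient and the stability of 2-periodic orbits on billiards}, Experiment. Math. 14 (2005), 299--306.

\bibitem[KS]{KS} A. Katok and J.-M. Strelcyn, with F. Ledrappier and F. Przytycki, \emph{Invariant manifolds, entropy and billiards; smooth maps with singularities}, Lecture Notes in Math. 1222, Springer, 1986.

\bibitem[LW]{LW} C. Liverani and M. Wojtkowski, \emph{Ergodicity in Hamiltonian systems}, Dynamics Reported (N.S.) 4, Springer, 1995, 130--202.

\bibitem[LLR]{LLR} \v{C}. Lozej, D. Lukman and M. Robnik, \emph{Effects of stickiness in the classical and quantum ergodic lemon billiard}, Phys. Rev. E 103 (2021); arXiv:2104.07102.

\bibitem[Mos]{Mos} J. Moser, \emph{Stable and random motions in dynamical systems}, Ann. of Math. Studies 77, Princeton University Press, 1973.

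\bibitem[Woj85]{Woj85} M. Wojtkowski, \emph{Invariant families of cones and Lyapunov exponents}, Ergodic Theory Dynam. Systems 5 (1985), 145--161.

\bibitem[Woj86]{Woj86} M. Wojtkowski, \emph{Principles for the design of billiards with nonvanishing Lyapunov exponents}, Comm. Math. Phys. 105 (1986), 391--414.

\bibitem[ZZ]{ZZ} S. Zelditch and M. Zworski, \emph{Ergodicity of eigenfunctions for ergodic billiards}, Comm. Math. Phys. 175 (1996), 673--682.

\end{thebibliography}

\end{document}
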